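\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mainprop}[main]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\def\Diff{\operatorname{Diff}}
\def\Lip{\operatorname{Lip}}
\def\supp{\operatorname{supp}}
\def\PH{\mathcal{PH}}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cP{\mathcal P}
\def\cE{\mathcal E}
\def\eps{\varepsilon}

\title[Finitely many classes of large entropy]{Partially hyperbolic diffeomorphisms with a finite number of chain classes of large entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

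\begin{document}

\begin{abstract}
We prove a spectral decomposition theorem in positive entropy for partially hyperbolic diffeomorphisms whose center has a dominated splitting into one-dimensional bundles. For every $\chi>0$ and $1\le r\le\infty$, a $C^r$ open and dense set of them has finitely many chain recurrence classes of entropy at least $\chi$. We assume no entropy gap, no bound on the Lyapunov exponents and no center foliation. As an application, for a $C^1$ generic diffeomorphism away from homoclinic tangencies, every class of positive entropy is a homoclinic class, and finitely many of these carry all the ergodic measures of entropy at least $\chi$. This proves Bonatti's finiteness conjecture for classes whose entropy is bounded away from zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Smale's spectral decomposition theorem \cite{Sma67}, the recurrence of a uniformly hyperbolic diffeomorphism splits into finitely many transitive pieces. Each piece has one measure of maximal entropy \cite{Bow75}, so these systems have finitely many ergodic measures of maximal entropy (MMEs).

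Buzzi, Crovisier and Sarig recovered this picture for $C^\infty$ surface diffeomorphisms \cite{BCS22}. There may be infinitely many homoclinic classes, but for each $\chi>0$ only finitely many have entropy larger than $\chi$. Their finiteness theorem for MMEs rests on this spectral decomposition.

In higher dimension the known results concern the top of the entropy spectrum. Finiteness of MMEs holds for accessible systems with compact center leaves in dimension three \cite{HHTU12}, and under several entropy gap or continuity conditions \cite{MP24,BCS25,BLT26}. Mongez, Pacifico and Poletti \cite{MPP25} studied partially hyperbolic diffeomorphisms whose center splits into lines. Their hypotheses keep the center exponents of the MMEs away from zero. This gives invariant manifolds of uniform size, and hence finitely many classes containing an MME.

In this paper we prove a spectral decomposition at every positive level of entropy, for an open and dense subset of that whole family. At these levels the center exponents cannot be kept away from zero.

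\subsection*{Chain recurrence classes of partially hyperbolic diffeomorphisms}
Let $M$ be a closed manifold of dimension $d$ and $f$ a diffeomorphism of $M$.

\begin{definition}
We write $x\dashv y$ if for every $\delta>0$ there is a $\delta$-pseudo-orbit of positive length from $x$ to $y$. A point is \emph{chain recurrent} if $x\dashv x$. Its \emph{chain recurrence class}, or simply its \emph{class}, is $\{y:x\dashv y\dashv x\}$. The entropy of a class is the topological entropy of $f$ on it.
\end{definition}

\begin{definition}
For $r\in\{1,2,\dots,\infty\}$, let $\PH^r(M)$ be the open set of $C^r$ diffeomorphisms with a dominated splitting
\begin{equation}\label{e.split}
E^{ss}\oplus E_1\oplus\dots\oplus E_k\oplus E^{uu}
\end{equation}
of $TM$, where $E^{ss}$ is uniformly contracted, $E^{uu}$ is uniformly expanded and $\dim E_i=1$.
\end{definition}

\begin{main}\label{t.A}
Let $1\le r\le\infty$ and $\chi>0$. There is a $C^r$ open and $C^r$ dense subset of $\PH^r(M)$ on which the number of chain recurrence classes with entropy at least $\chi$ is finite and locally bounded.
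\end{main}

Some diffeomorphisms have to be excluded. An example is the product of an Anosov map with a circle diffeomorphism that is close to the identity and has infinitely many sinks.

\begin{main}\label{t.B}
Let $1\le r<\infty$. For $f$ in a residual subset of $\PH^r(M)$:
\begin{enumerate}
\item[(a)] the classes of positive entropy are finite in number, or form a sequence whose entropies tend to zero;
\item[(b)] each of them contains a hyperbolic periodic orbit.
\end{enumerate}
\end{main}

The closest earlier finiteness result is due to Crovisier, Potrie and Sambarino \cite{CPS20}. For $k=1$ they found a $C^1$ open and dense set with finitely many quasi-attractors. Their proof uses that quasi-attractors are saturated by strong unstable leaves, which is not true of a general class.

\subsection*{Diffeomorphisms away from tangencies}
A diffeomorphism is \emph{away from tangencies} if it is not a $C^1$ limit of diffeomorphisms with a homoclinic tangency. Bonatti conjectured that a $C^1$ generic diffeomorphism away from tangencies has finitely many classes \cite{Bon11}. In particular it should have no \emph{aperiodic class}, that is, no class without periodic points. Crovisier, Sambarino and Yang \cite{CSY15} proved that each of its classes has a splitting \eqref{e.split}. Our proof is local, so it applies to these classes.

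\begin{main}\label{t.C}
For every $\chi>0$, the number of classes with entropy at least $\chi$ is finite and locally bounded on a $C^1$ open and dense set of the diffeomorphisms away from tangencies.

For a $C^1$ generic diffeomorphism away from tangencies, every aperiodic class has zero entropy, and for every $\chi>0$ finitely many homoclinic classes support all the ergodic measures with entropy at least $\chi$.
\end{main}

The hypothesis on tangencies cannot be dropped. Buzzi, Crovisier and Fisher \cite{BCF18} found locally generic $C^1$ diffeomorphisms with infinitely many homoclinic classes of entropy bounded away from zero.

\subsection*{Measures of maximal entropy}
By Theorem \ref{t.B}, the MMEs of a generic $f$ with positive entropy lie in finitely many classes, and the entropies of the other classes stay below $h_{\rm top}(f)$ by a definite amount. The elementary part of the proof also gives the next statement, which needs no genericity. It removes the restriction on the index from the finiteness criterion of \cite{MPP25}.

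\begin{mainprop}\label{p.D}
Let $f\in\PH^1(M)$ be of class $C^{1+}$ and let $\alpha>0$. Then $f$ has finitely many MMEs with no Lyapunov exponent in $[-\alpha,\alpha]$.
\end{mainprop}

We do not count the other MMEs inside a class. Our method also uses positive entropy in an essential way, and it leaves the full conjecture open.

\begin{question}
Can a generic $f\in\PH^r(M)$ have infinitely many classes with entropies tending to zero?
\end{question}

\subsection*{Idea of the proofs}
\textbf{Theorems \ref{t.A}, \ref{t.B} and \ref{t.C}} follow from one statement: near a generic map, all the classes of entropy at least $\chi$ meet a fixed Pesin block. If this fails, we obtain a limit measure $\mu$ of positive entropy for which some center exponent has mean zero. If that exponent takes both signs on the ergodic components of $\mu$, a semicontinuity argument gives a contradiction (Section \ref{s.blocks}). The main case is when it vanishes almost everywhere.

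In that case, positive entropy gives exponentially many pseudo-orbits with almost the same endpoints as a typical orbit segment. In Section \ref{s.random} we make a sparse random perturbation at every scale. Typical segments of the \emph{perturbed} map avoid the perturbation at their own scale. Some of the alternative pseudo-orbits cross it exactly once, and they realize any prescribed small translation and dilation along the center.

Using one scale after another, we steer any nearby unstable disc towards a typical orbit. In Section \ref{s.blender} this closes a loop, and the alternatives to one segment of the loop form a blender. The blender robustly forces the nearby classes to meet a Pesin block.

Blenders are due to Bonatti and D\'iaz \cite{BD96}. The idea of producing them by random perturbation comes from \cite{MY01,MS12,ACW21}, where the starting point is a hyperbolic set. Here no hyperbolic set is available, and the measure to be treated is known only after the perturbation has been made.

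\section{Preliminaries}

\subsection{Chain recurrence}
Classes are compact and invariant. The support of an ergodic measure lies in one class, which we call the class of the measure. The relation $x\dashv y$ is transitive and closed in $(f,x,y)$. If $x$ is chain recurrent, then $z\dashv x$ whenever the forward orbit of $z$ is asymptotic to that of a point in the class of $x$. Likewise $x\dashv z$ whenever the backward orbit is.

A map whose values are compact subsets of a compact metric space is upper semicontinuous if its graph is closed. We use the classical fact that the continuity points of such a map form a residual set.

\subsection{The local setting}\label{ss.local}
Fix a compact set $N\subset M$ and write $\Lambda_g=\bigcap_{t\in\mathbb Z}g^t(N)$. Let $f_*$ be away from tangencies, and assume that $\Lambda_{f_*}$ has a splitting \eqref{e.split}. We allow $k=0$ and trivial extremal bundles. For $g$ in a $C^1$ neighborhood $\cU$ of $f_*$, the set $\Lambda_g$ has such a splitting, which is continuous in $(g,x)$. For $0\le i\le k$ put
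\[
E^{s,i}=E^{ss}\oplus E_1\oplus\dots\oplus E_i,\qquad E^{u,i}=E_{i+1}\oplus\dots\oplus E_k\oplus E^{uu}.
\]
Define $\varphi_i=\varphi_i^g=\log\|Dg|E_i\|$ for $1\le i\le k$. Let $\varphi_0=\log\|Dg|E^{ss}\|$ and $\varphi_{k+1}=-\log\|(Dg|E^{uu})^{-1}\|$. If an extremal bundle is trivial, we use a large constant of the appropriate sign instead.

Take an adapted metric \cite{Gou07} in which the bundles are almost orthogonal, and reduce $\cU$. Then there are $\eta>0$ and $\Theta\ge2$ such that every $g\in\cU$ satisfies $\Lip(g^{\pm1})\le\Theta$ and
\begin{equation}\label{e.gap}
\varphi_0\le-4\eta,\qquad \varphi_{k+1}\ge4\eta,\qquad \varphi_i+4\eta\le\varphi_{i+1}\quad(0\le i\le k).
\end{equation}

We denote Birkhoff sums by $S_n$ and write $\lambda_i(\nu)=\int\varphi_i\,d\nu$. An ergodic measure on $\Lambda_g$ is \emph{$\alpha$-hyperbolic} if $|\lambda_i(\nu)|>\alpha$ for $1\le i\le k$. An invariant measure is \emph{$j$-neutral} if $\lambda_j$ vanishes on almost all of its ergodic components.

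\subsection{Entropy}
The next theorem combines robust entropy expansiveness \cite{LVY13} with \cite[Theorem 3.5]{Bow72}; see also \cite[Section 4]{MPP25}.

\begin{theorem}\label{t.usc}
If $\cU$ is small enough, there is $\delta_*>0$ such that $h_\nu(g)=h_\nu(g,\cP)$ for every $g\in\cU$, every $g$-invariant $\nu$ and every finite partition $\cP$ of diameter less than $\delta_*$. The map $(g,\nu)\mapsto h_\nu(g)$ is upper semicontinuous.
\end{theorem}

Until Section \ref{s.proofs}, $r\ge1$ is a finite integer and $\cU^r=\cU\cap\Diff^r(M)$ carries the $C^r$ topology.

\section{Pesin blocks and invariant manifolds}\label{s.blocks}

For $g\in\cU$, $0\le i\le k$, $C\ge0$ and $\alpha>0$, let
\begin{align*}
B^s_i(g,C,\alpha)&=\{x\in\Lambda_g: S_n\varphi_i(x)\le C-\alpha n\text{ for all }n\ge0\},\\
B^u_i(g,C,\alpha)&=\{x\in\Lambda_g: S_n\varphi_{i+1}(g^{-n}x)\ge\alpha n-C\text{ for all }n\ge0\}.
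\end{align*}
These conditions are closed in $(g,x)$. The \emph{Pesin block} is
\[
B_\alpha(g)=\bigcup_{i=0}^k B^s_i(g,0,\alpha)\cap B^u_i(g,0,\alpha).
\]
We recall the stable manifold theorem for dominated splittings; see \cite[Theorem 5.5]{HPS77}, \cite[Section 8]{ABC11} and \cite[Section 4]{AB12}.

\begin{theorem}\label{t.manifolds}
Fix $f\in\cU$, $C$ and $\alpha$. For $g$ in a $C^1$ neighborhood of $f$, every $x\in B^s_i(g,C,\alpha)$ is the center of a $C^1$ disc $W^s_{\rm loc}(x)$ of uniform size, tangent at $x$ to $E^{s,i}$. The disc depends continuously on $(g,x)$ in the $C^1$ topology. Its points $z$ satisfy $d(g^nx,g^nz)\le C'e^{-\alpha n/2}d(x,z)$ for $n\ge0$, with $C'$ uniform. The symmetric statement holds for $B^u_i(g,C,\alpha)$ and $W^u_{\rm loc}$.
\end{theorem}

Hence there is $\delta>0$ such that $W^u_{\rm loc}(x)$ meets $W^s_{\rm loc}(x')$ transversely whenever $x\in B^u_i$, $x'\in B^s_i$ and $d(x,x')<\delta$. If both points are chain recurrent, then $x\dashv x'$. Covering $M$ by finitely many sets of diameter less than $\delta$ gives the following.

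\begin{corollary}\label{c.count}
For fixed $\alpha$, the number of classes of $g$ that meet $B_\alpha(g)$ is locally bounded on $\cU$.
\end{corollary}

The next lemma is a version of the selection of simultaneous hyperbolic times, which goes back to Liao.

\begin{lemma}\label{l.record}
Let $0<\alpha\le\eta$ and $T\in\mathbb N\cup\{\infty\}$. Let $\nu$ be an ergodic measure on $\Lambda_g$ with $\lambda_{i+1}(\nu)>\alpha$. If the set
\[
X=\{x\in\Lambda_g:S_n\varphi_i(x)\le-\alpha n\text{ for all integers }0\le n\le T\}
\]
has positive measure, then so does $X\cap B^u_i(g,0,\alpha)$.
\end{lemma}

\begin{proof}
For almost every $x\in X$, the sequence $S_n(\varphi_{i+1}-\alpha)(g^{-n}x)$, $n\ge0$, tends to $+\infty$. Let $n_0$ be a time where it is minimal and put $z=g^{-n_0}x$. Minimality gives $z\in B^u_i(g,0,\alpha)$ and $S_n\varphi_{i+1}(z)\le\alpha n$ for $n\le n_0$. By \eqref{e.gap}, $S_n\varphi_i(z)\le-\alpha n$ for $n\le n_0$. Since $x\in X$, we get $z\in X$. So almost every point of $X$ has an iterate in $X\cap B^u_i(g,0,\alpha)$.
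\end{proof}

\begin{corollary}\label{c.hyp}
If $\alpha\le\eta$, every $\alpha$-hyperbolic ergodic measure gives positive mass to $B_\alpha(g)$.
\end{corollary}

\begin{proof}
Take $i$ with $\lambda_i(\nu)<-\alpha<\alpha<\lambda_{i+1}(\nu)$, and take $T=\infty$. A typical orbit is in $X$ at a time $n\ge0$ that maximizes $S_n(\varphi_i+\alpha)$. So $\nu(X)>0$ and Lemma \ref{l.record} applies.
\end{proof}

\subsection{Limit measures with exponents of both signs}

\begin{lemma}\label{l.mixed}
Every $f$ in a residual subset of $\cU^r$ has the following property. Let $g_n\to f$ in $\cU^r$, and let $\nu_n$ be ergodic measures on $\Lambda_{g_n}$ with $\nu_n\to\mu$ and $\lambda_j(\nu_n)\to0$. If $\mu$ is not $j$-neutral, then there is $\alpha>0$ such that the class of $\nu_n$ meets $B_\alpha(g_n)$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Let $Z_{j,\alpha}(g)$ be the set of pairs $(x,x')$ in a common class with
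\[
x\in B^s_j(g,0,\alpha)\cap B^u_j(g,0,\alpha),\qquad x'\in B^u_{j-1}(g,0,\alpha).
\]
It depends upper semicontinuously on $g$. Let $f$ be a continuity point for all $j$ and all rational $\alpha$.

We have $\lambda_j(\mu)=0$. So for some rational $\alpha\le\eta$, the set $\supp\mu$ carries ergodic measures with $\lambda_j<-2\alpha$ and with $\lambda_j>2\alpha$. In particular some $x\in\supp\mu$ satisfies $S_t\varphi_j(x)\le-2\alpha t$ for all $t\ge0$. For each finite $T$ and all large $n$, Lemma \ref{l.record} therefore applies to $\nu_n$ with $i=j$. Along a subsequence we obtain
\[
z_n\in\supp\nu_n\cap B^u_j(g_n,0,\alpha),\qquad z_n\to z\in B^s_j(f,0,\alpha)\cap B^u_j(f,0,\alpha).
\]
The same argument for the inverse maps gives $z'_n\in\supp\nu_n\cap B^s_{j-1}(g_n,0,\alpha)$ converging to some $z'\in B^u_{j-1}(f,0,\alpha)$.

Then $(z,z')\in Z_{j,\alpha}(f)$. By continuity it is a limit of pairs $(x_n,x_n')\in Z_{j,\alpha}(g_n)$. For large $n$, Theorem \ref{t.manifolds} gives $z_n\dashv x_n$ and $x'_n\dashv z'_n$. So the point $x_n\in B_\alpha(g_n)$ belongs to the class of $\nu_n$.
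\end{proof}

\section{Neutral limit measures}\label{s.wild}

\begin{definition}
An invariant measure $\mu$ of $g\in\cU$ is \emph{wild} if, for every $\alpha>0$, there are pairs $(g',\nu')$ arbitrarily close to $(g,\mu)$ in the $C^1\times$weak$^*$ topology such that $\nu'$ is ergodic for $g'$, and its class is contained in $N$ and carries no $\alpha$-hyperbolic measure.
\end{definition}

This condition is closed in $(g,\mu)$. By Theorem \ref{t.usc}, the compact set
\[
W(g)=\{(\mu,t):\mu\text{ is wild for }g,\ 0\le t\le h_\mu(g)\}
\]
depends upper semicontinuously on $g$.

\begin{proposition}\label{p.key}
If $f$ is a continuity point of $W$ on $\cU^r$, then every $j$-neutral wild measure of $f$ has zero entropy.
\end{proposition}

The proof ends in Section \ref{s.blender}. Suppose that $\mu$ is wild and $j$-neutral, with $h_\mu(f)=4\chi>0$. Fix a partition $\cP$ as in Theorem \ref{t.usc} with $\mu(\partial\cP)=0$. The \emph{name} of a finite sequence of points is the word formed by the atoms that contain them.

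\subsection{Choice of the constants}
To each integer $\ell$, called a \emph{level}, we attach the numbers
\begin{gather*}
\rho=\Theta^{-4\ell},\qquad \tau=\rho^R,\qquad \kappa=\tau/\rho,\qquad \eps=\tau^{D/2},\qquad \omega=e^{-\beta\ell},\qquad K=\omega^{-1/4},\\
n=L\ell,\qquad m=\lceil2\eta^{-1}\log(1/\tau)\rceil.
\end{gather*}
We add the subscript $\ell$ when several levels appear. The perturbations of level $\ell$ will be supported in balls of radius about $\rho$, and will translate by about $\tau$ and dilate by about $\kappa$. The constants are chosen in this order.
\begin{enumerate}
\item $D$ is an integer with $D\ge5+4\eta^{-1}\log\Theta$, and $R=2D+r+2$. Then $\Theta^m\eps\le\tau^2$.
\item $0<\beta\le\eta$ satisfies $\rho\le\omega^{10}$ and $8(d+d^2)\beta\le\chi/10$.
\item $L\ge2$ is an integer such that $m\le n$ and $\eps^{-2d-2}e^{-L\chi\ell/3}\le e^{-\chi\ell}$ for all $\ell$.
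\item $\theta=\beta/(\beta+4R\log\Theta)$, and $B\ge100LD/\theta$ is an integer.
\item $0<\gamma\le\eta/4$ satisfies $6\gamma B\le\beta/4$ and $5\gamma B\le\chi/40$. Call two words of length $\ell$ \emph{close} if they differ in at most $2\gamma\ell$ places. We take $\gamma$ so small that each word is close to at most $e^{\chi\ell/100}$ words.
\item $c_*=\chi/(2\log\#\cP)$, and $0<\gamma_0<\min\{\chi,c_*\gamma/4\}$.
\end{enumerate}
Statements about a level are meant for all large $\ell$, and the constants in $O(\cdot)$ do not depend on $\ell$.

\subsection{Choice of the neighborhoods}
Extend $G=E^{s,j-1}$, $E=E_j$ and $F=E^{u,j}$ continuously from $\Lambda_f$ to a neighborhood. Extend $\varphi_j^f$ to a continuous function $\varphi$ on $M$. Fix thin cones around $G$, $G\oplus E$, $E\oplus F$ and $F$. A \emph{frame} is a splitting $T_xM=G'\oplus E'\oplus F'$ whose four corresponding spaces lie in these cones. In a frame we write vectors as $(s,c,u)$, use the maximum of the three norms, and identify $E'$ with $\mathbb R$ by choosing a unit vector.

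If the cones are thin enough, we can choose an open set $V$, a compact neighborhood $V_0\subset V$ of $\Lambda_f$ and a $C^1$ open neighborhood $\cV\subset\cU$ of $f$ such that the following holds for $g\in\cV$.
\begin{itemize}
\item $\Lambda_g\subset\operatorname{int}V_0$, and the invariant splitting on $\Lambda_g$ gives frames.
\item Along orbits in $V$, the cones around $F$ and $E\oplus F$ are forward invariant and the other two are backward invariant. The corresponding graph transforms contract by $e^{-\eta}$.
\item In every frame at $x\in V$ we have $|\log\|Dg|E'\|-\varphi(x)|\le\gamma$. Moreover, $F'$ dominates $E'$ and $E'$ dominates $G'$ by a factor $e^{2\eta}$ in one step.
\end{itemize}
The \emph{oscillation} of a finite sequence $(x_t)$ is $\max_{t\le t'}|\sum_{t\le i<t'}\varphi(x_i)|$.

Let $\pi$ be a stationary Markov measure on $\cP^{\mathbb Z}$ of finite order $k_0$, with positive transition probabilities. Then $\pi(ww')\le C\pi(w)\pi(w')$ for all words $w,w'$. For a $g$-invariant measure $\nu$ put
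\[
I_g(\nu)=-\int\log\pi\big(\cP(g^{k_0}x)\,\big|\,\cP(x),\dots,\cP(g^{k_0-1}x)\big)\,d\nu(x).
\]
By Jensen's inequality, $I_g(\nu)\ge h_\nu(g,\cP)=h_\nu(g)$. Taking $k_0$ large and the transitions close to those of $\mu$, we arrange that $I_f(\mu)<4\chi+\gamma_0$.

Choose $\delta_0>0$ so that the closed $\delta_0$-neighborhood $\Delta$ of $\partial\cP$ has $\mu(\Delta)<\gamma_0$. Since $\mu$ is $j$-neutral, there is $L_0$ with $\int|S_{L_0}\varphi|\,d\mu<\gamma_0L_0$. These three inequalities persist for pairs near $(f,\mu)$. By the continuity of $W$ at $f$, every $g$ that is $C^r$ close enough to $f$ has a wild measure $\mu_g$ with
\begin{equation}\label{e.mug}
\begin{gathered}
4\chi-\gamma_0<h_{\mu_g}(g)\le I_g(\mu_g)<4\chi+\gamma_0,\\
\mu_g(\Delta)<\gamma_0,\qquad \int|S_{L_0}\varphi|\,d\mu_g<\gamma_0L_0 .
\end{gathered}
\end{equation}
We will construct a map $g$ for which this is impossible.

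\section{Dynamics along pseudo-orbits}\label{s.routes}

In this section $g$ and $\tilde g$ belong to a $C^2$ bounded subset of $\cV$.

Suppose that $g^tx\in V$ for $|t|\le m$. Push $F$ and $E\oplus F$ forward from $g^{-m}x$ to $x$, and pull $G$ and $G\oplus E$ back from $g^mx$ to $x$. This determines a frame, which we call the \emph{$\ell$-frame of $g$} at $x$.

\begin{lemma}\label{l.frames}
Where they are defined, the $\ell$-frames of $g$ are $Dg$-invariant up to $O(\tau^2)$. On $\Lambda_g$ they are within $O(\tau^2)$ of the invariant splitting.

If $d(x,\tilde x)=O(\eps)$, and the $1$-jets of $g$ and $\tilde g$ differ by $O(\eps)$ at $g^tx$ for $|t|\le m$, then the $\ell$-frames of $g$ at $x$ and of $\tilde g$ at $\tilde x$ differ by $O(\tau^2)$.
\end{lemma}

\begin{proof}
The first part follows from the contraction of the graph transforms, because $e^{-\eta m}\le\tau^2$. In the second part, the two orbits and the derivatives along them stay within $O(\Theta^m\eps)=O(\tau^2)$ of each other for $|t|\le m$. The same contraction gives the conclusion.
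\end{proof}

\begin{definition}\label{d.route}
An \emph{$\ell$-route} of $g$ of length $p$ is a sequence $x_0,\dots,x_p\in V$ with frames such that, on the closed ball of radius $\tau/\omega^2$,
\[
\exp_{x_{t+1}}^{-1}\circ\, g\circ\exp_{x_t}(s,c,u)=(A^s_ts,\ a_tc+b_t,\ A^u_tu)+\cE_t(s,c,u),
\]
where $A^s_t$ and $A^u_t$ are linear and
\begin{gather*}
|\log|a_t|-\varphi(x_t)|\le2\gamma,\qquad \|A_t^s\|\le e^{-\eta}|a_t|,\qquad \|(A^u_t)^{-1}\|\le e^{-\eta}|a_t|^{-1},\\
|b_t|\le\tau/\omega,\qquad \sup|\cE_t|<\omega^5\tau,\qquad \Lip\cE_t<\omega^5\kappa .
\end{gather*}
Write the composition of the maps $c\mapsto a_tc+b_t$ as $c\mapsto ac+b$. We call $a$ the \emph{multiplier} and $b$ the \emph{shift}. A route between two points of $\Lambda_g$ is required to use the invariant splitting at its ends.
\end{definition}

\begin{remark}\label{r.orbit}
An orbit segment of $g$, with its $\ell$-frames or with the invariant splitting, is a route with zero shift. Indeed $\Lip\cE_t=O(\tau/\omega^2)=O(\omega^8\kappa)$. This remains true if we move the endpoints by $O(\eps)$ and their frames by $O(\tau^2)$. Routes between points of $\Lambda_g$ can be concatenated.
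\end{remark}

We describe the dynamics along a route in Shilnikov's cross coordinates.

\begin{lemma}\label{l.branch}
Consider an $\ell$-route with length $p\in[L\ell,B\ell]$ and oscillation at most $4\gamma B\ell$. Then $K^{-1}\le|a|\le K$. For every $g'$ that is $C^1$ close enough to $g$, there is a map $\Phi(s,c,u')=(s',c',u)$, defined for $|s|,|c|,|u'|\le\tau$, such that
\[
(g')^p\exp_{x_0}(s,c,u)=\exp_{x_p}(s',c',u').
\]
The difference $\Phi-(0,ac+b,0)$ is bounded by $\omega^4\tau$ and is $\omega^4\kappa$-Lipschitz. The corresponding orbit segments stay within $O(\tau/\omega^2)$ of the route.
\end{lemma}

We call $\Phi$ the \emph{branch} of the route.

\begin{proof}
The bounds on $\cE_t$ persist for $g'$. Write $a_{t,t'}$, $A^s_{t,t'}$ and $A^u_{t,t'}$ for the products from time $t$ to time $t'$. Then $|a_{t,t'}|^{\pm1}\le e^{6\gamma B\ell}\le K$, and both $A^s_{t,t'}$ and $(A^u_{t,t'})^{-1}$ have norm at most $Ke^{-\eta(t'-t)}$. A sequence $v_t=(s_t,c_t,u_t)$ is an orbit with $s_0=s$, $c_0=c$ and $u_p=u'$ exactly when
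\begin{align*}
s_t&=A^s_{0,t}s+\sum_{i<t}A^s_{i+1,t}\,\cE^s_i(v_i),\\
c_t&=a_{0,t}c+\sum_{i<t}a_{i+1,t}\,(b_i+\cE^c_i(v_i)),\\
u_t&=(A^u_{t,p})^{-1}u'-\sum_{t\le i<p}(A^u_{t,i+1})^{-1}\cE^u_i(v_i).
\end{align*}
The right side maps the ball $\max_t|v_t|\le\tau/\omega^2$ into itself, with Lipschitz constant at most $pK\omega^5\kappa$. So it has a unique fixed point, which is $2K$-Lipschitz in $(s,c,u')$.

The terms involving $\cE$ add up to at most $pK\omega^5\tau$, and their sum is $2pK^2\omega^5\kappa$-Lipschitz in the data. Finally, $A^s_{0,p}$ and $(A^u_{0,p})^{-1}$ have norm at most $K\tau^2$. These bounds give the lemma.
\end{proof}

A \emph{$u$-disc of level $\ell$} at $x\in\Lambda_g$ is the image under $\exp_x$ of the graph $(s,c)=\Gamma(u)$ of a $1$-Lipschitz map on $\{|u|\le\tau\}$. An \emph{$s$-disc} is defined in the same way by $(c,u)=\Gamma(s)$. The \emph{offset} of a disc is $|\Gamma(0)|$. We write $\Gamma^c(0)$ for the center coordinate of $\Gamma(0)$.

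\begin{lemma}\label{l.discs}
In Lemma \ref{l.branch}, suppose that the route joins two points of $\Lambda_g$. Let $\Gamma$ be a disc of level $\ell$ with offset at most $\tau/2$.
\begin{enumerate}
\item[(a)] If $\Gamma$ is a $u$-disc at $x_0$, its image contains a $u$-disc at $x_p$ with offset at most $|a\Gamma^c(0)+b|+\omega^3\tau/2$.
\item[(b)] If $\Gamma$ is an $s$-disc at $x_p$ and $|\Gamma^c(0)-b|\le|a|\tau/2$, its preimage contains an $s$-disc at $x_0$ with offset at most $|\Gamma^c(0)-b|/|a|+\omega^3\tau/2$.
\end{enumerate}
In both cases the orbits joining the two discs follow the branch.
\end{lemma}

\begin{proof}
For (a), fix $u'$ and solve $(s,c)=\Gamma(u)$, where $u$ is the last component of $\Phi(s,c,u')$. For (b), fix $s$ and solve $(c',u')=\Gamma(s')$ for $(c,u')$, after dividing the center equation by $a$.

Each of these is a fixed point equation for a contraction of the ball of radius $\tau$. The new graph has Lipschitz constant $O(K\omega^4\kappa)$. Since $|u|,|s'|\le\omega^4\tau$, its position differs from the one given by the affine map by $O(K\omega^4\tau)$.
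\end{proof}

\section{A random perturbation at all scales}\label{s.random}

\subsection{The construction}
Take a $C^\infty$ diffeomorphism $f_0$ that is $C^r$ close to $f$, and a large integer $\ell_0$. For each level $\ell\ge\ell_0$ fix a maximal $\rho$-separated subset of $M$. Its points are the \emph{sites} of level $\ell$.

Let $\psi$ be a radial bump function equal to $1$ on the ball of radius $2$ and supported in the ball of radius $3$. The \emph{labels} of a site $z$ are the vector fields given in the chart $\exp_z$ by
\[
v\longmapsto\psi(v/\rho)\,(w+\Xi v).
\]
Here the vector $w$ ranges over a grid of mesh $\omega^6\tau$ in a ball of radius $C\tau/\omega$. The linear map $\Xi$ ranges over a grid of mesh $\omega^6\kappa$ in a ball of radius $C\kappa/\omega$. For a suitable constant $C$, the labels have these properties.
\begin{itemize}
\item Each site has at most $Q=e^{\chi\ell/10}$ labels.
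\item Each label has $C^i$ norm $O(\tau\omega^{-1}\rho^{-i})$.
\item At a point within $\rho$ of $z$, consider a $1$-jet with value at most $\tau/\omega$ and derivative at most $\kappa/\omega$. Some label realizes it up to $O(\omega^6\tau)$ in the value and $O(\omega^6\kappa)$ in the derivative.
\end{itemize}

Put $f_\ell=f_0$ for $\ell<\ell_0$. For $\ell\ge\ell_0$ we define $f_\ell$ inductively. The \emph{name} of a site of level $\ell$ is the name of the first $\ell$ points of its orbit under $f_{\lceil\ell/D\rceil-1}$. Let $q=e^{-\chi\ell/10}$, and make the following choices independently.
\begin{itemize}
\item Each word of length $\ell$ is \emph{open} with probability $q$, and \emph{closed} otherwise.
\item Each site with an open name is \emph{active} with probability $q$. All other sites are inactive.
\item Each active site receives a uniformly chosen label.
\end{itemize}
Let $X_\ell$ be the sum of the labels of the active sites of level $\ell$. Define $h_\ell(x)=\exp_xX_\ell(x)$ and $f_\ell=h_\ell\circ f_{\ell-1}$.

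The supports at one level have bounded overlap, so $\|X_\ell\|_{C^{r+1}}=O(\rho)$. Hence $f_\ell$ converges in the $C^{r+1}$ topology to a diffeomorphism $g$, which is as close to $f_0$ as we wish if $\ell_0$ is large. So we may assume that all these maps lie in a $C^2$ bounded subset of $\cV$, and that \eqref{e.mug} holds for $g$ whatever the random choices. Summing the tails gives
\begin{gather}
d_{C^0}(g,f_{\lceil\ell/D\rceil-1})\le\rho,\label{e.tail0}\\
g=H\circ h_{D\ell}\circ\dots\circ h_\ell\circ f_{\ell-1}\quad\text{with}\quad d_{C^1}(H,\mathrm{id})\le\eps.\label{e.tail1}
\end{gather}

\subsection{Pseudo-orbits that cross the perturbation once}
A \emph{chain} of level $\ell$ is an $\eps$-pseudo-orbit $x_0,\dots,x_n$ of $f_{\ell-1}$, where $n=L\ell$, such that:
\begin{itemize}
\item $f_{\ell-1}^i(x_t)\in V_0$ for all $t$ and all $|i|\le m$;
\item its points are more than $10\rho$ apart;
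\item its oscillation is at most $2\gamma n$.
\end{itemize}
We give its points the $\ell$-frames of $f_{\ell-1}$. By Lemma \ref{l.frames}, the chain is a route of $f_{\ell-1}$ with zero shift. Its linear maps $A_t=(A^s_t,a_t,A^u_t)$ are the diagonal blocks of the derivatives at the origin. Let $a$ be its multiplier.

Partition $M$ into $O(\eps^{-d})$ cells of diameter at most $\eps$. Orient $E$ on each cell that meets $V_0$; this orients the center line of every frame there. The \emph{type} of a chain consists of the cells of $x_0$ and $x_n$, the sign of $a$, and the integer part of $\eps^{-1}\log|a|$. There are at most $\eps^{-2d-2}$ types.

A site of level $\ell'\in[\ell,D\ell]$ is \emph{adjacent} to a chain if it is within $4\rho_{\ell'}$ of one of its points. A chain has $O(\ell^2)$ adjacent sites. It is \emph{clean} if all their names are closed. A \emph{control site} of a chain is a site of level $\ell$ within $\rho$ of some $x_t$ with $1\le t\le n$. A type is \emph{rich} if the control sites of its clean chains have, altogether, at least $e^{\chi\ell/2}$ different names.

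A \emph{target} consists of a type, a sign $\sigma=\pm1$, and a multiple $b$ of $\omega^5\tau$ in $[-\tau,\tau]$. A word \emph{realizes} the target if it is the name of a control site $z$ of a chain of that type, say near $x_t$, such that:
\begin{itemize}
\item $z$ is active, and no other site adjacent to the chain is active;
\item up to the errors above, the label of $z$ has at $x_t$ the value $(0,b/a_{t,n},0)$ and the derivative $(s,c,u)\mapsto(0,\sigma\kappa c,0)$.
\end{itemize}
Such a label exists, because $|b/a_{t,n}|\le K\tau$.

\begin{lemma}\label{l.switch}
Almost surely, for all large $\ell$, every target whose type is rich is realized by some word.
\end{lemma}

\begin{proof}
Condition on the levels below $\ell$. This fixes the chains of level $\ell$ and the names of all sites of levels in $[\ell,D\ell]$. The \emph{state} of a word records whether it is open and, if so, the choices made at the sites with that name. The states of the words of these levels are independent, and they form a finite probability space.

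Fix a target and an integer $J$. Let $\Omega$ be the event that the type is rich but no word realizes the target. For each outcome $\xi\in\Omega$, choose $P=\lceil e^{\chi\ell/2}\rceil$ clean chains $x^i$ of that type, with control sites $z_i$ whose names $w_i$ are distinct.

Call a set $I$ of $J$ indices \emph{compatible} if, for distinct $i,i'\in I$, no site adjacent to $x^i$ has name $w_{i'}$. Each chain has $O(\ell^2)$ adjacent sites, so at least half of the $\binom PJ$ sets are compatible.

For compatible $I$, let $\Omega(\xi,I)$ be the set of outcomes that satisfy the following conditions.
\begin{itemize}
\item All words other than the $w_i$, $i\in I$, have the same state as in $\xi$.
\item For $i\in I$, the word $w_i$ is open and $z_i$ is active with a label suited to the target.
\item For $i\in I$, the other sites named $w_i$ and adjacent to $x^i$ are inactive.
\end{itemize}
Since $(1-q)^{O(\ell^2)}\ge1/2$, we have $\mathbb P(\Omega(\xi,I))\ge\mathbb P(\xi)\,(q^2/2Q)^J$.

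In any of these outcomes, each $w_i$ with $i\in I$ realizes the target. No other word does. Indeed, such a word would still realize the target after we close the $w_i$, and closing them gives back $\xi$. So the outcome determines $\{w_i:i\in I\}$, and then $\xi$. The sets $\Omega(\xi,I)$ are therefore pairwise disjoint, and
\[
\mathbb P(\Omega)\cdot\frac12\binom PJ\Big(\frac{q^2}{2Q}\Big)^J\le1 .
\]
As $Pq^2/Q\ge e^{\chi\ell/5}$, this gives $\mathbb P(\Omega)=O(e^{-J\chi\ell/5})$.

There are at most $\eps^{-2d-3}$ targets. For a large fixed $J$, the union bound is summable in $\ell$, and the Borel--Cantelli lemma applies.
\end{proof}

Let $Z^1_\ell$ be the set of words of length $\ell$ that are close to an open word. The expectation of $\pi(Z^1_\ell)$ is at most $qe^{\chi\ell/100}$. So almost surely $\pi(Z^1_\ell)\le e^{-\chi\ell/20}$ for all large $\ell$. From now on we fix an outcome, and hence a map $g$, that satisfies this bound and Lemma \ref{l.switch}.

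\subsection{Typical orbits of the perturbed map}
An ergodic measure $\nu$ on $\Lambda_g$ is \emph{good} if
\[
h_\nu(g)\ge2\chi,\qquad I_g(\nu)\le h_\nu(g)+\gamma,\qquad \nu(\Delta)\le\gamma,\qquad\Big|\int\varphi\,d\nu\Big|\le\gamma .
\]
We write $y_t=g^ty$.

\begin{proposition}\label{p.flex}
Let $\nu$ be good. There is a measurable function $\ell_*$, finite $\nu$-almost everywhere, such that the following holds for $\ell\ge\ell_*(y)$.
\begin{enumerate}
\item[(a)] Every segment of length $p$ of $(y_t)_{|t|\le B\ell}$ has oscillation at most $\gamma(p+\ell)$.
\item[(b)] Let $|t|\le B\ell/2$, and let $a$ be the derivative of $g^n$ along $E_j(y_t)$. There is a finite family of $\ell$-routes in $V_0$ from $y_t$ to $y_{t+n}$, of length $n$ and oscillation at most $3\gamma n$. For every $\sigma=\pm1$ and $|b|\le\tau$, one of them has multiplier $a(1+\sigma\kappa)(1+O(\tau))$ and shift within $2\omega^5\tau$ of $b$.
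\end{enumerate}
\end{proposition}

\begin{proof}
Call a word $w$ of length $\ell$ \emph{light} if $\pi(w)\le e^{-\chi\ell}$. A \emph{window} is a segment of $\ell$ points of $(y_t)_{|t|\le B\ell}$. By Birkhoff's theorem, for almost every $y$ and all large $\ell$, item (a) holds, and every window has a light name and at most $2\gamma\ell$ points in $\Delta$. Any sequence that stays within $\delta_0$ of a window therefore has a name close to the name of that window.

\smallskip\noindent\emph{Step 1: rare words do not occur.}
For each $\ell$, let $Z_\ell$ be a set of words of a common length with $\pi(Z_\ell)\le e^{-\chi\ell/20}$. We claim that for almost every $y$ and all large $\ell$, the name $w$ of $(y_t)_{|t|\le B\ell}$ has no subword in $Z_\ell$.

Apply Birkhoff's theorem to $\log\pi(w)$, and the Shannon--McMillan--Breiman theorem on symmetric intervals \cite{Lin01} to $\log\nu(w)$. Since $I_g(\nu)\le h_\nu(g,\cP)+\gamma$, we get $\nu(w)\le e^{5\gamma B\ell}\pi(w)$ for all large $\ell$. The words that satisfy this inequality and contain a subword in $Z_\ell$ have total $\nu$-measure at most $3B\ell\,e^{-\chi\ell/40}$. This is summable, and the claim follows.

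\smallskip\noindent\emph{Step 2: the orbit avoids the perturbation.}
Let $\ell'\in[\ell,D\ell]$ and $|t|\le(B-1)\ell$. By \eqref{e.tail0}, a site of level $\ell'$ within $4\rho_{\ell'}$ of $y_t$ has a name close to that of $y_t,\dots,y_{t+\ell'-1}$. By Step 1 applied to $Z^1_{\ell'}$, this name is closed.

So $h_\ell,\dots,h_{D\ell}$ are the identity on the ball of radius $\rho_{D\ell}$ around $y_t$. By \eqref{e.tail1}, this part of the orbit is an $\eps$-pseudo-orbit of $f_{\ell-1}$, along which the $1$-jets of $g$ and $f_{\ell-1}$ differ by $O(\eps)$. Now let $|t|\le B\ell/2+n$. The $f_{\ell-1}$-orbit of $y_t$ stays in $V_0$ for $m$ steps in both directions. By Lemma \ref{l.frames}, the $\ell$-frame of $f_{\ell-1}$ at $y_t$ is within $O(\tau^2)$ of the invariant splitting of $g$.

\smallskip\noindent\emph{Step 3: there are no close returns.}
Let $Z^2_\ell$ consist of the words of length $n+\ell$ for which, for some $p\in[\ell,n]$, the subword of length $\ell$ at position $p$ is light and close to the initial one. Then $\pi(Z^2_\ell)\le Cn\,e^{\chi\ell/100}e^{-\chi\ell}$, so Step 1 applies.

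Suppose that $d(y_t,y_{t+p})\le10\rho$ with $|t|\le B\ell/2+n$ and $1\le p\le n$. If $p<\ell$, replace $p$ by a multiple in $[\ell,2\ell)$. In either case $d(y_{t+i},y_{t+p+i})\le20\ell\rho\Theta^{3\ell}<\delta_0$ for $0\le i<\ell$. This produces a subword in $Z^2_\ell$, which is impossible.

Hence $y_t,\dots,y_{t+n}$ is a clean chain whenever $|t|\le B\ell/2$.

\smallskip\noindent\emph{Step 4: this chain has rich type.}
For each type that is not rich, list the names of the control sites of its clean chains. Form all concatenations of $L$ light words, each close to a name in the list. Let $Z^3_\ell$ be the union of these sets over such types. By the choice of $L$,
\[
\pi(Z^3_\ell)\le\eps^{-2d-2}\big(Ce^{\chi\ell/2}e^{\chi\ell/100}e^{-\chi\ell}\big)^L\le e^{-\chi\ell}.
\]
Each of the points $y_{t+1+i\ell}$, $0\le i<L$, is within $\rho$ of a control site. If the type were not rich, the name of $y_{t+1},\dots,y_{t+n}$ would thus belong to $Z^3_\ell$, contrary to Step 1.

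\smallskip\noindent\emph{Step 5: the routes.}
By Lemma \ref{l.switch}, each target of this type is realized on some chain $(x_i)$, with control site near $x_{i_0}$, say. The points of a chain are more than $10\rho$ apart, and $\tau/\omega^2\ll\rho_{D\ell}$. So on the balls of Definition \ref{d.route} we have $g=H\circ f_{\ell-1}$, except at the step that arrives at $x_{i_0}$. At that step $g=H\circ h_\ell\circ f_{\ell-1}$, and in the chart at $x_{i_0}$,
\[
h_\ell(s,c,u)=\big(s,\ (1+\sigma\kappa)c+b/a_{i_0,n},\ u\big)+\cE(s,c,u).
\]
On a ball of radius $O(\tau/\omega^2)$ we have $|\cE|=O(\omega^6\tau)$. The mesh of the labels, the change of chart and the second derivative of the label contribute the three terms of
\[
\Lip\cE=O(\omega^6\kappa+\tau/\omega^2+\kappa^2/\omega^3)=O(\omega^6\kappa).
\]
So $(x_i)$ is a route of $g$ with shift $b$, whose multiplier is $1+\sigma\kappa$ times that of the chain.

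The two chains have the same type. Their multipliers therefore agree up to a factor $1+O(\eps)$, and by Step 2 both equal $a(1+O(n\tau^2))$. Their endpoints agree up to $\eps$, and the frames there agree up to $O(\tau^2)$. Replacing the endpoints of $(x_i)$ by $y_t$ and $y_{t+n}$, with the invariant splitting, gives the required route. Rounding $b$ to a multiple of $\omega^5\tau$ proves (b).

All the conditions imposed on $y$ are Borel, so $\ell_*$ can be taken measurable.
\end{proof}

\section{Blenders along typical orbits}\label{s.blender}

We keep the map $g$ of Section \ref{s.random}. Given a large level $\ell_1$, call a disc \emph{initial} if it has level $\ell_1$ and offset at most $\omega_{2\ell_1}\tau_{2\ell_1}$.

\begin{lemma}\label{l.steer}
Let $\ell_1\ge\ell_*(y)$ be large. There are times $t(\ell)\le3L\ell/\theta$, defined for $\ell\ge2\ell_1$, nondecreasing in $\ell$ and depending only on $\ell$ and $\ell_1$, such that the following holds for $g'$ in a $C^1$ neighborhood of $g$ that depends on $y$ and $\ell$.

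The image under $(g')^{t(\ell)}$ of any initial $u$-disc at $y$ contains a $u$-disc of level $\ell$ at $y_{t(\ell)}$ with offset at most $\omega^3\tau$. The orbits joining the two discs lie in $V$ and have oscillation at most $4\gamma t(\ell)$. The same holds for $s$-discs and backward iterates.
\end{lemma}

\begin{proof}
Starting from $\ell$, apply $\ell'\mapsto\lceil\ell'/(1+\theta)\rceil$ until the result is at most $2\ell_1$. We use these levels in increasing order and spend $L\ell'$ iterates at level $\ell'$. Let $t(\ell)$ be the total time. Consecutive levels have ratio at least $1+\theta/2$. So the step at level $\ell'$ ends by time $3L\ell'/\theta\le B\ell'/2$, and Proposition \ref{p.flex}(b) is available for it.

Suppose that a step starts with a $u$-disc $\Gamma$ whose offset is at most $\omega\tau$ at the current level. Choose the route with $\sigma=1$ and $b=-a(1+\kappa)\Gamma^c(0)$. Lemma \ref{l.discs} gives a disc with offset at most $\omega^3\tau$. By the definition of $\theta$, this is smaller than the value of $\omega\tau$ at the next level, so we can continue. For $s$-discs choose $b=\Gamma^c(0)$.

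Only finitely many routes are involved, so one neighborhood of $g$ works for all of them. The bound on the oscillation follows from the bound for the routes and the uniform continuity of $\varphi$.
\end{proof}

\begin{lemma}\label{l.blender}
Let $o\in\Lambda_g$. Consider a finite family of $\ell$-routes from $o$ to $o$ of the same length $T$, as in Lemma \ref{l.branch}. Assume that every $b\in[-\tau,\tau]$ is within $2\omega^5\tau$ of one of their shifts. Assume also that either all multipliers satisfy $|a|\le1-\kappa/2$, or all satisfy $|a|^{-1}\le1-\kappa/2$.

Let $g'$ be $C^1$ close to $g$, and let $y'$ belong to a class of $g'$ contained in $N$. Suppose that there are a $u$-disc $D^u$ and an $s$-disc $D^s$ of level $\ell$ at $o$, with offsets at most $\omega\tau$, such that $y'\dashv x$ for all $x\in D^u$ and $x\dashv y'$ for all $x\in D^s$. Then the class of $y'$ carries a $\kappa/(5T)$-hyperbolic measure.
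\end{lemma}

\begin{proof}
Assume first that the multipliers contract. By Lemma \ref{l.discs}(b), any $s$-disc with offset at most $\omega\tau$ pulls back, along a suitable branch, to another such disc. Pull $D^s$ back $J$ times, and take the point with $s=0$ on the last disc. We obtain branches $\Phi_0,\dots,\Phi_{J-1}$ and an orbit $v_i=(s_i,c_i,u_i)$ of $(g')^T$ that follows them. It satisfies $|v_i|\le2\omega\tau$, $|u_0|\le\omega^4\tau$ and $v_J\in D^s$.

Let $\Gamma$ define $D^u$. We look for a second orbit $\bar v_i$ with
\[
(\bar s_0,\bar c_0)=\Gamma(\bar u_0),\qquad(\bar s_{i+1},\bar c_{i+1},\bar u_i)=\Phi_i(\bar s_i,\bar c_i,\bar u_{i+1}),\qquad\bar u_J=u_J .
\]
Put $e_i=\omega\tau(1-\kappa/4)^i$, and consider the box
\[
|\bar s_i-s_i|\le6e_i,\qquad|\bar c_i-c_i|\le6e_i,\qquad|\bar u_i-u_i|\le e_i\qquad(0\le i\le J).
\]
The right sides of the equations map this box into itself. For the first equation, this holds because $|\Gamma(\bar u_0)|\le3\omega\tau$. For the center component of the second, it holds because $1-\kappa/2+\omega^4\kappa\le1-\kappa/4$. The other two components are $\omega^4\kappa$-Lipschitz. Brouwer's theorem gives a solution. It starts on $D^u$ and ends within $6e_J$ of $D^s$.

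If the multipliers expand, we reverse time. We push $D^u$ forward by Lemma \ref{l.discs}(a), and in the fixed point problem we solve the center equation for $\bar c_i$. The box is now $|\bar c_i-c_i|,|\bar u_i-u_i|\le6e_{J-i}$ and $|\bar s_i-s_i|\le e_{J-i}$. We obtain an orbit that starts within $6e_J$ of $D^u$ and ends on $D^s$.

Let $J\to\infty$ and take a limit of the midpoints of these orbits. It belongs to the class of $y'$, and its full $(g')^T$-orbit follows branches of the family inside the ball of radius $8\omega\tau$.

Along this orbit $E_j$ lies in the center cone. Let $\dot c$ and $\dot c'$ be the center coordinates of a nonzero vector in $E_j$ and of its image under $D(g')^T$. The Lipschitz bound for the branch gives
\[
|\dot c'-a\dot c|\le\omega^4\kappa\max\{|\dot c|,|\dot c'|\}.
\]
So $\log|\dot c'/\dot c|$ has constant sign, and its absolute value lies in $[\kappa/4,\log2K]$. Every ergodic measure on the closure of the orbit therefore satisfies $\kappa/(4T)\le|\lambda_j|\le\eta$. By \eqref{e.gap}, its other center exponents have absolute value at least $3\eta$.
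\end{proof}

Let $C_0=2L_0\sup|\varphi|$. For $g'\in\cV$ define
\[
\mathcal R(g')=B^s_{j-1}(g',C_0,3\eta)\cap B^u_j(g',C_0,3\eta).
\]

\begin{proposition}\label{p.anchor}
Let $\nu$ be good. For $\nu$-almost every $y$ there are an open set $O_y\ni y$, a $C^1$ neighborhood $\cV_y$ of $g$ and $\alpha_y>0$ with the following property. If $g'\in\cV_y$, then every class of $g'$ that is contained in $N$ and meets $O_y\cap\mathcal R(g')$ carries an $\alpha_y$-hyperbolic measure.
\end{proposition}

\begin{proof}
We have $\lambda_{j+1}(\nu)\ge4\eta-2\gamma>3\eta$. So the sets
\[
Y=\{\ell_*\le C_1\}\cap B^u_j(g,C_1,3\eta),\qquad C_1\in\mathbb N,
\]
cover almost every point. By Poincar\'e recurrence, we may assume that $y\in Y$ and that $y$ is a limit of points $y_T\in Y$ with $T\to\infty$.

By Theorem \ref{t.manifolds}, we can choose a large $\ell_1\ge C_1$, and then a small $O_y$, so that the following holds for $g'$ near $g$. The local unstable manifolds of the points of $O_y\cap Y$ under $g$, and both local manifolds of the points of $O_y\cap\mathcal R(g')$ under $g'$, contain initial discs at every point of $O_y\cap\Lambda_g$.

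Take a large $T$ with $y_T\in O_y\cap Y$, and put
\[
\ell=\lceil2T/B\rceil,\qquad t^*=t(D\ell),\qquad o=y_{t^*+n}.
\]
Then $B\ell/3\le T\le B\ell/2$. By the choice of $B$, we have $t^*+n\le T/4$.

\smallskip\noindent\emph{Closing a loop.}
Apply Lemma \ref{l.steer} to $g$, up to level $D\ell$, and to the initial disc at $y$ contained in $W^u_{\rm loc}(y_T)$. It gives a point $z$ of this disc with $d(g^{t^*}z,y_{t^*})\le\eps$. The backward orbit of $z$ follows that of $y_T$. By the choice of $L$ and $B$,
\[
d(g^{-(T-t^*-n)}z,\,o)=O(e^{-\eta B\ell/4})\le\eps .
\]
The orbit segment between these two iterates of $z$ lies in $V$, and so do $m$ further iterates at each end. By Remark \ref{r.orbit}, it gives an $\ell$-route from $o$ to $y_{t^*}$ with length $T-n$ and zero shift.

Follow it by the routes from $y_{t^*}$ to $o$ given by Proposition \ref{p.flex}(b). We obtain routes from $o$ to $o$ of length $T$. Their oscillation is at most
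\[
(2\gamma T+\gamma\ell)+4\gamma t^*+3\gamma n\le4\gamma B\ell .
\]
Their multipliers are $a^*(1+\sigma\kappa)(1+O(\tau))$ for a single number $a^*$. Choose $\sigma=-1$ if $|a^*|\le1$, and $\sigma=1$ otherwise. The resulting family satisfies the hypotheses of Lemma \ref{l.blender}.

\smallskip\noindent\emph{Reaching the loop.}
Let $y'\in O_y\cap\mathcal R(g')$ belong to a class of $g'$ contained in $N$. By Lemma \ref{l.steer} at $y$, an iterate of $W^u_{\rm loc}(y')$ contains a $u$-disc of level $\ell$ at $y_{t(\ell)}$. By the same lemma at $y_T$, a backward iterate of $W^s_{\rm loc}(y')$ contains an $s$-disc of level $\ell$ at $y_{T-t(\ell)}$. Both offsets are at most $\omega^3\tau$.

The orbit of $y$ gives routes with zero shift from $y_{t(\ell)}$ to $o$ and from $o$ to $y_{T-t(\ell)}$. Their lengths lie in $[L\ell,B\ell]$, and Proposition \ref{p.flex}(a) bounds their oscillation. Lemma \ref{l.discs} carries the two discs to $o$, with offsets at most $(K+1)\omega^3\tau\le\omega\tau$.

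Lemma \ref{l.blender} now applies, with $\alpha_y=\kappa/(5T)$. We have used finitely many routes, so the argument is valid on a $C^1$ neighborhood $\cV_y$ of $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.key}]
Let $\mu_g$ be the wild measure in \eqref{e.mug}. Its entropy exceeds $3\chi$, and all entropies are at most $\log\#\cP$. So its ergodic components with entropy at least $2\chi$ have weight at least $2c_*$. By \eqref{e.mug} and Markov's inequality, the components that violate one of the other three conditions defining good measures have weight at most $4\gamma_0/\gamma<c_*$.

Hence the good components have weight larger than $c_*$. So some finite union $O$ of sets $O_y$ from Proposition \ref{p.anchor} has $\mu_g(O)>c_*$. Let $\alpha$ be the least of the corresponding $\alpha_y$.

Let $(g',\nu')$ be close to $(g,\mu_g)$, where $\nu'$ is ergodic and its class is contained in $N$. Then $\nu'(O)>c_*$, and the function $\phi=|S_{L_0}\varphi|/L_0$, formed with $g'$, has $\nu'$-integral less than $\gamma_0$. By the maximal ergodic inequality, all forward and backward Birkhoff averages of $\phi$ are at most $\eta/2$, outside a set of measure at most $4\gamma_0/\eta<c_*$.

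At a point $x$ where these averages are at most $\eta/2$, both $|S_p\varphi_j(x)|$ and $|S_p\varphi_j((g')^{-p}x)|$ are at most $\eta p+C_0$ for every $p\ge0$. By \eqref{e.gap}, such a point lies in $\mathcal R(g')$.

Thus the class of $\nu'$ meets $O\cap\mathcal R(g')$, and it carries an $\alpha$-hyperbolic measure. This holds for all such pairs near $(g,\mu_g)$, so $\mu_g$ is not wild. This contradiction proves the proposition.
\end{proof}

\section{Proof of the main results}\label{s.proofs}

We first state the local result, in the setting of Section \ref{ss.local}.

\begin{theorem}\label{t.local}
Let $1\le r<\infty$. Every $f$ in a residual subset of $\cU^r$ has the following properties.
\begin{enumerate}
\item[(a)] For every $\chi>0$ there are $\alpha>0$ and a $C^r$ neighborhood of $f$ such that, for $g$ in this neighborhood, every class in $N$ with entropy at least $\chi$ meets $B_\alpha(g)$.
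\item[(b)] Every class of $f$ in $N$ with positive entropy contains a hyperbolic periodic orbit.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f$ satisfy Lemma \ref{l.mixed} and be a continuity point of $W$.

If (a) fails, there are $g_n\to f$ and classes $C_n\subset N$ of $g_n$ that have entropy at least $\chi$ and do not meet $B_{1/n}(g_n)$. By Corollary \ref{c.hyp}, for large $n$ the class $C_n$ carries no $(1/n)$-hyperbolic measure. Choose ergodic measures $\nu_n$ on $C_n$ with entropy at least $\chi/2$. Along a subsequence, $\nu_n\to\mu$ and $\lambda_j(\nu_n)\to0$ for some $j$.

The measure $\mu$ is wild, and it has positive entropy by Theorem \ref{t.usc}. By Proposition \ref{p.key} it is not $j$-neutral. Lemma \ref{l.mixed} then gives $\alpha>0$ such that infinitely many $C_n$ meet $B_\alpha(g_n)$. This is a contradiction, because $B_\alpha(g_n)\subset B_{1/n}(g_n)$ for large $n$.

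For (b), take an ergodic measure of positive entropy on the class. If the class carried no hyperbolic measure, this measure would be wild and $j$-neutral for some $j$, contrary to Proposition \ref{p.key}. So the class carries a hyperbolic ergodic measure, whose stable and unstable bundles form a dominated splitting. Such a measure is supported on the homoclinic class of a hyperbolic periodic orbit \cite[Proposition 1.4]{Cro11}. That orbit lies in the same chain recurrence class.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.A} and \ref{t.B}]
Maps in $\PH^1(M)$ are away from tangencies, because the stable and unstable manifolds of a hyperbolic periodic orbit are tangent to complementary bundles $E^{s,i}$ and $E^{u,i}$. So $\PH^1(M)$ is covered by countably many sets $\cU$ as in Section \ref{ss.local}, with $N=M$. For finite $r$, both theorems follow from Theorem \ref{t.local} and Corollary \ref{c.count}.

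For $r=\infty$, take the union, over all finite $r$, of the smooth maps in the open set just obtained. This union is $C^\infty$ open. It is also dense. Indeed, every nonempty $C^\infty$ open set contains all the smooth maps in some nonempty $C^r$ open set, and smooth maps are $C^r$ dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.C}]
For a $C^1$ generic diffeomorphism, a class that contains a periodic orbit is its homoclinic class \cite{BC04}. For a generic $f_*$ away from tangencies, every class $C$ has a splitting \eqref{e.split}, possibly with $k=0$ or with trivial extremal bundles \cite[Theorem 1.1]{CSY15}. This splitting extends to the maximal invariant set in a compact neighborhood $N$ of $C$.

Since the relation $\dashv$ is closed, $C$ has an open neighborhood $O$ such that, for $g$ near $f_*$, every class of $g$ that meets $O$ lies in $N$. Finitely many such sets $O$ cover the chain recurrent set of $f_*$, and hence that of every nearby $g$.

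Apply Theorem \ref{t.local} with $r=1$, and Corollary \ref{c.count}, to each of the corresponding sets $N$. This proves the theorem on a neighborhood of $f_*$. Countably many of these neighborhoods cover an open and dense set of the diffeomorphisms away from tangencies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.D}]
Take $N=M$ and assume, as we may, that $\alpha\le\eta$. Cover $M$ by finitely many sets of diameter less than the number $\delta$ defined after Theorem \ref{t.manifolds}. By Corollary \ref{c.hyp}, each $\alpha$-hyperbolic MME gives positive mass to the intersection of one of these sets with $B^s_i(f,0,\alpha)\cap B^u_i(f,0,\alpha)$, where $E^{s,i}$ is its stable bundle.

If two measures share the set and the value of $i$, their Pesin manifolds intersect transversely in both directions on sets of positive measure. That is, they are homoclinically related. By \cite[Corollary 3.3]{BCS22}, homoclinically related hyperbolic MMEs of a $C^{1+}$ diffeomorphism are equal.
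\end{proof}

\end{document}
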